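\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Damped waves on compact hyperbolic manifolds of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact real hyperbolic manifold of any dimension, every nontrivial
H\"older continuous damping forces the energy of regular waves to decay
exponentially. This fails for some continuous dampings. The main estimate
also shows that semiclassical measures on these manifolds have full support.
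It rests on two fractal uncertainty principles for sets that need not be
porous on lines.
\end{abstract}

\maketitle

\section{Introduction}

Let $M=\Gamma\backslash\HH^{n+1}$, $n\geq1$, be a compact connected manifold
of constant curvature $-1$. Given a damping function $a\geq0$, $a\not\equiv0$,
consider the equation
\begin{equation}\label{e:wave}
(\partial_t^2-\Delta+2a(x)\partial_t)v=0,\qquad (v,\partial_tv)|_{t=0}=(v_0,v_1),
\end{equation}
and the energy $E(v(t))=\frac12\int_M|\partial_tv|^2+|\nabla v|^2\,dx$.
Put $\mathcal H^s=H^{s+1}(M)\times H^s(M)$. The main result places no condition
on the dimension or on the position of the damped region.

\begin{thm}\label{t:decay}
If $a$ is H\"older continuous, there are $C,\gamma>0$ such that for all
$s\in(0,1]$ and $t\geq0$,
\begin{equation}\label{e:decay}
E(v(t))\leq Ce^{-\gamma st}\|(v_0,v_1)\|_{\mathcal H^s}^2 .
\end{equation}
\end{thm}

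Any H\"older exponent is allowed, but continuity is not enough, even on surfaces.

\begin{thm}\label{t:continuous}
Fix a closed geodesic $\sigma\subset M$ and let
$\mathcal C=\{a\in C(M):a\geq0,\ a|_\sigma=0\}$, with the uniform metric.
For $a$ outside a meagre subset of $\mathcal C$, there are no $s,C,\gamma>0$
for which \eqref{e:decay} holds for all data and all $t\geq0$.
\end{thm}

\subsection{Eigenvalue problem}
The stationary form of \eqref{e:wave} involves
$P(\lambda)=-\Delta-\lambda^2-2ia\lambda$. Theorem \ref{t:decay} comes from
the following spectral gap.

\begin{thm}\label{t:gap}
If $a$ is H\"older continuous, there are $C,\gamma_0>0$ such that $P(\lambda)$
is invertible for $|\Re\lambda|\geq C$, $|\Im\lambda|\leq\gamma_0$, and there
\[
\|P(\lambda)^{-1}\|_{L^2\to L^2}\leq C|\lambda|^{-1+3|\Im\lambda|}\log|\lambda|.
\]
\end{thm}

The same estimate on long time propagation also controls undamped eigenfunctions.

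\begin{thm}\label{t:control}
Let $q\in C_c^\infty(T^*M)$, $q|_{S^*M}\not\equiv0$. For small $h$ and all $u\in H^2(M)$,
\[
\|u\|_{L^2}\leq C\|\Op_h(q)u\|_{L^2}+\frac{C\log(1/h)}{h}\|(-h^2\Delta-1)u\|_{L^2}.
\]
In particular, every semiclassical measure on $M$ has support equal to $S^*M$.
\end{thm}

\subsection{Previous results}
Exponential decay with no loss of derivatives is governed by the geometric
control condition; see Rauch--Taylor \cite{RT} and Lebeau \cite{Le}.
In negative curvature, Schenck \cite{Sc10,Sc11} obtained exponential decay for
regular data under a pressure condition. Jin \cite{Ji} removed that condition
for smooth $a$ on hyperbolic surfaces. He built on the case $n=1$ of
Theorem \ref{t:control}, due to Dyatlov--Jin \cite{DJ}, and on the fractal
uncertainty principle of Bourgain--Dyatlov \cite{BD}.
Dyatlov--Jin--Nonnenmacher \cite{DJN} extended both results to Anosov surfaces.

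In higher dimensions, Cohen \cite{Co} proved an uncertainty principle in which
one set is porous on balls and the other is porous on lines.
Kim--Miller \cite{KM} combined it with Ratner theory to show that the support
of a semiclassical measure on $M$ contains the cosphere bundle of a compact
immersed totally geodesic submanifold of dimension at least two.
Athreya--Dyatlov--Miller \cite{ADM} had earlier proved a result of this kind for
complex hyperbolic quotients. To our knowledge \cite{KM} is the closest
earlier work in dimension three and higher. It gives full support when $M$ has no
proper submanifold of this type. When such a submanifold avoids the damped
region, porosity on lines fails.

We overcome this obstruction as follows. The boundary at infinity of a lift of the
submanifold is a sphere. A sphere is curved at the scale of its radius, and
this scale corresponds to the time at which a trajectory arrives near the
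submanifold. By the restriction estimate of Du--Zhang \cite{DuZ}, each visit
gives a gain exponential in its duration. For the time between visits we prove a
version of Cohen's theorem which needs holes at only a positive proportion of
scales, and these scales may depend on the point. Trajectories that stay near
one lift are handled by the ordinary uncertainty principle.

The decomposition into words follows \cite{DJ,Ji}, the iteration over scales
follows \cite{BD}, and the use of unipotent dynamics follows \cite{ADM,KM}.
Lemma \ref{l:holmgren} adapts the subharmonicity proof of the microlocal
Holmgren theorem \cite{Sj}. For $n=1$ it is a form of Beurling's gap
theorem \cite[Chapter VII]{Ko}.

\subsection{Organization of the paper}
Section \ref{s:prelim} collects the geometric and microlocal tools and states
the key estimate, Theorem \ref{t:key}. Section \ref{s:fup} contains the two
uncertainty principles. Theorem \ref{t:key} is proved in
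Section \ref{s:key}, and the four theorems above in Section \ref{s:proofs}.

\section{Preliminaries}\label{s:prelim}

We write $X(r)$ for the closed $r$-neighborhood of a set $X$. Unmarked norms are
$L^2$ norms or operator norms on $L^2$. Subsets of $\R^n$ are Borel.

\subsection{Dynamics of the geodesic flow}
Let $\varphi_t$ be the homogeneous geodesic flow. Sets and functions on $S^*M$
are extended homogeneously to $T^*M\setminus0$. Let $\Sigma\subset\HH^{n+1}$ be
a totally geodesic subspace, and let $D_\Sigma(t)$ be the distance to $\Sigma$
along a unit speed geodesic. The function $D_\Sigma$ is convex, and
\begin{equation}\label{e:convex}
D_\Sigma(t_1),D_\Sigma(t_2)\leq R\ \Longrightarrow\
D_\Sigma(t)\leq C_R(e^{t_1-t}+e^{t-t_2}),\quad t_1\leq t\leq t_2 .
\end{equation}
Indeed, in the hyperboloid model the component of the geodesic normal to the
span of $\Sigma$ has length $\sinh D_\Sigma$ and has the form $Ae^t+Be^{-t}$.

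In an upper half-space model $\R^n\times(0,\infty)$, let $\rho(x,t)$ be the
downward unit covector at $(x,e^{-t})$, or its projection to $S^*M$.
The boundary $\partial\Sigma$ is a sphere of some dimension, whose radius we
denote by $e^{-t_\Sigma}$, or it is flat, in which case $t_\Sigma=-\infty$.
Elementary geometry gives
\begin{gather}
d((x,e^{-t}),\Sigma)\leq e^t d(x,\partial\Sigma)+e^{t_\Sigma-t},\label{e:near1}\\
d((x,e^{-t}),\Sigma)\leq R\ \Longrightarrow\
d(x,\partial\Sigma)\leq C_Re^{-t},\quad t_\Sigma\leq t+R.\label{e:near2}
\end{gather}
A \emph{plane} is a totally geodesic subspace of dimension between $2$ and $n$.

\begin{lem}\label{l:geometry}
Given finitely many nonempty open sets $W\subset S^*M$, there are $R_0,r_0>0$
and a locally finite $\Gamma$-invariant family $\mathcal P$ of planes such that
the following holds for each $W$, in every upper half-space model.
\begin{enumerate}
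\item[(a)] Every ball of radius $R_0e^{-t}$ in $\R^n$ contains a ball of radius
$r_0e^{-t}$ on which $\rho(\cdot,t)\in W$.
\item[(b)] For each $L>0$ there are $m\in\mathbb N$ and $\nu>0$ such that every
$(x,t)$ has one of these properties:
\begin{enumerate}
\item[(b1)] for each unit vector $v$ there is $r\in[0,e^{m-t}]$ such that
$\rho(x',t)\in W$ whenever $|x'-x-rv|<\nu e^{m-t}$;
\item[(b2)] some $\Sigma\in\mathcal P$ lies within distance $R_0$ of both
$(x,e^{-t})$ and $(x,e^{L-t})$.
\end{enumerate}
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows by compactness from the density of all strong unstable leaves \cite{Eb}.

For (b) we may pass to a subgroup of index at most two and assume
$\Gamma\subset G=\mathrm{SO}_0(n+1,1)$; at the end we enlarge $\mathcal P$ to
make it invariant under the original group. Let $o=(0,1)$ and let $u_r\in G$ be
translation by $re_1$. (If $n=1$, treat $u_{-r}$ as well.) Choose a continuous
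$f\geq0$ on $\Gamma\backslash G$, supported in the preimage of $W$, with mean $2$.

We use the theorem of Dani--Margulis \cite[Theorem 3]{DM}. It gives finitely
many proper closed subgroups $H_i$, with $H_i\cap\Gamma$ a lattice in $H_i$, and
compact sets $C_i\subset\{g:gu_rg^{-1}\in H_i\text{ for all }r\}$, with this
property. For each compact $F\subset\Gamma\backslash G$ disjoint from the
images of the $C_i$, and all $T$ large depending on $F$,
\begin{equation}\label{e:DM}
\Big|\frac1T\int_0^Tf(\Gamma gu_r)\,dr-2\Big|<1,\qquad \Gamma g\in F.
\end{equation}

Let $H=H_i$ with $C_i\neq\emptyset$, and let $H^0$ be its identity component.
The orbit $\Gamma\backslash\Gamma H$ is closed \cite[Theorem 1.13]{Rag}, so
$H\cap\Gamma$ is cocompact in $H$. Suppose $H^0$ fixed a point of
$\overline{\HH^{n+1}}$. This would be the unique fixed point of a unipotent
subgroup, so $H$ would fix it too. Then $H\cap\Gamma$ would preserve a geodesic,
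and the orbits of $H$ would stay at bounded distance from that geodesic.
Unipotent orbits do not, so $H^0$ has no such fixed point.

Let $\Sigma_i$ be a minimal $H^0$-invariant totally geodesic subspace. Then
$\dim\Sigma_i\geq2$ and $H^0$ acts irreducibly on the corresponding Lorentz
space. A connected Lie subgroup of $\mathrm{SO}(k,1)$ acting irreducibly on
$\R^{k,1}$ is $\mathrm{SO}_0(k,1)$ \cite{DO}. Hence $H^0$ is transitive on
$\Sigma_i$, and $\Sigma_i\neq\HH^{n+1}$ because $H\neq G$. The limit set of $H^0$ is
$\partial\Sigma_i$, so $H$ preserves $\Sigma_i$, and $H\cap\Gamma$ acts
cocompactly on it. Thus $\mathcal P=\bigcup_i\Gamma\Sigma_i$ is locally finite.

For $g\in C_i$ we have $g\infty\in\partial\Sigma_i$. If $R_0$ is large, the whole
ray from $go$ to $g\infty$ is therefore within $R_0-1$ of $\Sigma_i$. So
\eqref{e:DM} applies to the compact set $F$ of those $\Gamma g$ for which no
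$\Sigma\in\mathcal P$ is at distance less than $R_0$ from both $go$ and
$g(0,e^L)$. For $m$ large, each $\Gamma g\in F$ has $f(\Gamma gu_r)\geq1$ for some
$r\in[0,e^m]$. Now take $g$ to be a similarity sending $o$ to $(x,e^{-t})$ and
the direction $e_1$ to $v$, and use the uniform continuity of $f$.
\end{proof}

\subsection{Anisotropic calculi and long time propagation}
Put
\[
\Lambda=\sqrt{-\Delta},\quad U(t)=e^{-it\Lambda},\quad A(t)=U(-t)AU(t),\quad
\tau=\lfloor\tfrac1{100}\log(1/h)\rfloor .
\]
Our symbols depend on $h$ and are supported in a fixed compact subset of
$\{1/2<|\xi|<2\}$. Let $S_0$ be the class with
$\partial^\alpha b=\cO(h^{-|\alpha|/30})$, and let $\Op=\Op_h$ be a standard
quantization \cite{Zw}. Let $L_s,L_u$ be the weak stable and unstable foliations.
In the classes $S_s,S_u$, a derivative along $L_s$, respectively $L_u$, costs
$h^{-1/30}$, and any other derivative costs $h^{-3/5}$. These are the classes
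$S^{\mathrm{comp}}_{L,3/5,1/30}$ of \cite[Appendix]{DJ}, which extends
\cite[\S3]{DZ} and is valid in all dimensions. Denote their quantizations by
$\Op^s,\Op^u$.

We use the following facts from these references, with constants uniform over
bounded sets of symbols. In each calculus the operators are bounded on $L^2$,
and a product of two operators is the quantization of the product of their symbols
up to $\cO(h^{1/3})$. On $S_0$ the three quantizations agree up to $\cO(h^{1/3})$.
Consequently
\begin{equation}\label{e:move}
\Op^s(b_+q)\Op^u(b_-)=\Op^s(b_+)\Op^u(qb_-)+\cO(h^{1/3}),\qquad q\in S_0 .
\end{equation}
For $b\in S_0$ and $0\leq t\leq55\tau$, the symbols $b\circ\varphi_t$ and
$b\circ\varphi_{-t}$ are bounded in $S_s$ and $S_u$ respectively. Egorov's theorem for
bounded times has error $\cO(h^{11/30})$ in these classes. Applying it
$\cO(\tau)$ times gives
\begin{equation}\label{e:egorov}
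\begin{split}
\Op(b)(t)&=\Op^s(b\circ\varphi_t)+\cO(h^{1/3}),\\
\Op(b)(-t)&=\Op^u(b\circ\varphi_{-t})+\cO(h^{1/3}).
\end{split}
\end{equation}

\subsection{Decay of the propagator along rarely damped trajectories}

\begin{thm}\label{t:key}
Let $\mathcal U\subset S^*M$ be open and nonempty. There are $\alpha,\beta>0$
such that if $b\in S_0$ and
\[
\#\{j\in\{0,\dots,\tau-1\}:\varphi_j(\rho)\in\mathcal U\}\leq\alpha\tau
\quad\text{for all }\rho\in\supp b,
\]
then $\|(U(\tau)\Op(b))^{220}\|\leq Ch^\beta$.
\end{thm}

\section{Fractal uncertainty principles}\label{s:fup}

A set $X\subset\R^n$ is \emph{$\nu$-porous at scale $r$} if every ball of radius
$r$ contains a ball of radius $\nu r$ disjoint from $X$. In this section $N$ is an
integer and
\begin{equation}\label{e:porous}
X\text{ is $\nu_0$-porous at all scales }r\in[e^{-N},1].
\end{equation}
The \emph{spectrum} of $f$ is $\supp\hat f$, and $\one_Y(D)$ is the Fourier
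multiplier by $\one_Y$. Fix a Schwartz function $\phi\geq0$ with $\phi(0)>0$,
$\int\phi=1$ and spectrum in the unit ball. Put $\phi_r=r^n\phi(r\,\cdot)$.

\subsection{Holes at a positive proportion of scales}
We say that $\xi$ is \emph{$\nu$-screened from $Y$ at scale $r$} if for each unit
vector $v$ there is $t\in[0,r]$ with $d(\xi+tv,Y)\geq\nu r$. We always take $\nu\leq1$.

\begin{prop}\label{p:screen}
Given $\nu_0,\nu,\theta>0$, there are $C,\beta>0$ with the following property.
If \eqref{e:porous} holds and each $\xi\in Y$ is $\nu$-screened from $Y$ at
$\theta N$ or more of the scales $e,e^2,\dots,e^N$, then
$\|\one_X\one_Y(D)\|\leq Ce^{-\beta N}$.
\end{prop}

Porosity on lines implies screening at every scale, so this contains the main
theorem of \cite{Co}, though with an ineffective exponent.

\begin{lem}\label{l:holmgren}
Let $f\in\mathcal S'(\R^n)$ vanish on a nonempty open set. If $0$ is
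$\nu$-screened from $Y=\supp\hat f$ at a sequence of scales $\lambda\to\infty$,
then $f=0$.
\end{lem}

\begin{proof}
Suppose $F=\supp f$ is nonempty. Translate $f$ so that $0$ is a point of $F$
nearest to some point outside $F$. Then there are a unit vector $v$ and
$r\in(0,1]$ with $d(pv,F)=p$ for $0\leq p\leq r$. Consider the entire function
\[
f_\lambda(z)=\int e^{-\lambda(z-y)^2/2}f(y)\,dy
=(2\pi\lambda)^{-n/2}\int e^{iz\cdot\eta-|\eta|^2/(2\lambda)}\hat f(\eta)\,d\eta .
\]
Insert smooth cutoffs to small neighborhoods of $F$ and $Y$ in the two
pairings. With $d_1=\min(d,1)$, this gives, locally uniformly as $\lambda\to\infty$,
\begin{equation}\label{e:fbi}
\frac{\log|f_\lambda(x+iy)|}{\lambda}\leq
\frac{|y|^2-\max\{d_1(x,F),d_1(-y,Y/\lambda)\}^2}{2}+o(1).
\end{equation}

Let $p_0=\min(r,\nu/4)$, $0<\delta\leq p_0/2$, and $x\in\R^n$ with $|x|\leq\delta^2$.
On the rectangle of $\zeta=p+iq$ with $-\delta\leq p\leq p_0-\delta$, $|q|\leq2$,
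consider the subharmonic function
\[
\Psi(\zeta)=\lambda^{-1}\log|f_\lambda(x+\zeta v)|+\tfrac12\Re\zeta^2 .
\]
By \eqref{e:fbi}, $\Psi\leq\frac12(p^2-d_1(x+pv,F)^2)+o(1)\leq2\delta^2$ for large
$\lambda$. For $\lambda$ in our sequence there is $t\in[0,1]$ with
$d(tv,Y/\lambda)\geq\nu$. So on the segment $p=p_0-\delta$, $|q+t|\leq\nu/2$,
\eqref{e:fbi} gives $\Psi\leq p^2/2-\nu^2/8+o(1)\leq-\nu^2/16$.

The rectangle has fixed size, and $0$ is at distance $\delta$ from the midpoint of
its left side. By Hopf's lemma the harmonic measure of the segment, seen from $0$, is
at least $c\delta$, with $c>0$ independent of $\delta$ and $t$. Thus
$\Psi(0)\leq2\delta^2-c\delta\nu^2/16$, which is negative for a small fixed
$\delta$. Hence $f_\lambda$ is exponentially small on $\{|x|\leq\delta^2\}$ along
the sequence. Since $(\lambda/2\pi)^{n/2}f_\lambda\to f$ in $\mathcal S'$, we get
$0\notin F$, a contradiction.
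\end{proof}

\begin{lem}\label{l:onescale}
Given $\nu_0,\nu,\theta,\eps>0$, there is $L\in\mathbb N$ with the following
property. Let $O\subset\R^n$ contain a ball of radius $\nu_0$ inside every unit
ball. Given $Y$, let $Z$ be the set of $\xi$ which, for every $1\leq\ell\leq L$, are
$\nu$-screened from $Y$ at $\theta\ell$ or more of the scales $e,\dots,e^\ell$.
Then every $f\in L^2$ with spectrum in $Y$ satisfies
\[
\|\one_Z(D)f\|^2\leq L\|\one_Of\|^2+\eps\|f\|^2 .
\]
\end{lem}

\begin{proof}
Let $\psi$ be a Schwartz function of norm one with spectrum in the unit ball.
The map $Vf(x,\xi)=(2\pi)^{-n/2}\langle f,e^{i\xi\cdot}\psi(\cdot-x)\rangle$ is an
isometry into $L^2(\R^{2n})$. Let $w(z)=c\langle z\rangle^{-2n-1}$ have integral
one on $\R^{2n}$. We claim that for some $L$, independent of $O,Y,f$,
\begin{equation}\label{e:pointwise}
|Vf|^2\leq L\,w*|V(\one_Of)|^2+\eps\,w*|Vf|^2\quad\text{on }\R^n\times Z(1).
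\end{equation}
Integrating \eqref{e:pointwise} over $\R^n\times Z(1)$ proves the lemma.

Suppose the claim fails for every $L$. After translation, modulation and
normalization we obtain $O_L,Y_L,f_L$ and $\xi_L\in Z_L$ with $|\xi_L|\leq1$ and
\[
|Vf_L(0)|=1,\qquad\int w|Vf_L|^2\leq\eps^{-1},\qquad
\int w|V(\one_{O_L}f_L)|^2\leq L^{-1}.
\]
Since $V$ is an isometry which maps Schwartz functions to Schwartz functions,
$\one_{O_L}f_L\to0$ in $\mathcal S'$, and a subsequence of $f_L$ converges in
$\mathcal S'$ to some $f\neq0$. Along a further subsequence all the $O_L$ contain
one ball of radius $\nu_0/2$, and $f$ vanishes there.

By a diagonal argument, the sets of $j$ for which $\xi_L$ is $\nu$-screened from $Y_L$
at scale $e^j$ converge to a set $J$ with $\#(J\cap[1,\ell])\geq\theta\ell$ for
all $\ell$. So $J$ is infinite. For $j\in J$ and a unit vector $v$, a limit of the
holes of $Y_L$ gives $t\in[0,e^j]$ with $d(tv,\supp\hat f)\geq\nu e^j-1$.
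Lemma \ref{l:holmgren}, with $\nu/2$, now gives $f=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:screen}]
1. Take $L$ from Lemma \ref{l:onescale} with parameters $\nu_0/2$, $\nu/2$,
$\theta/2$ and $\eps=\theta/4$. For $\xi\in Y$ let $J(\xi)\subset[1,N]$ be the set of
exponents of its screened scales. For $0\leq k\leq N$ put
\[
Y_k=\{\xi\in Y:\#(J(\xi)\cap(k,k+\ell])\geq\theta\ell/2\text{ for }1\leq\ell\leq L\}.
\]
Each $\xi\in Y$ belongs to at least $\theta N/2-L$ of the $Y_k$. To see this, start at
$k=0$. Advance by one if $\xi\in Y_k$, and otherwise jump over an interval
$(k,k+\ell]$ which violates the inequality. Stop once $k>N-L$. The jumps
cover at most $\theta N/2$ elements of $J(\xi)$.

2. For $K$ to be chosen, let $\chi_k=\one_{X(\nu_0e^{-k}/4)}*\phi_{Ke^k}$. Then
$0\leq\chi_k\leq1$. As $K\to\infty$, uniformly, $\chi_k\to1$ on $X$ and $\chi_k\to0$ on
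$O_k=\R^n\setminus X(\nu_0e^{-k}/2)$. Assume $\chi_k\leq1/2$ on $O_k$. Set
\[
c=\frac3{4L},\quad g_k(\xi)=\max\Big\{0,1-\frac{4d(\xi,Y_k)}{\nu e^k}\Big\},\quad
w_k=e^{-c(g_k-\eps)/2}.
\]
If $\xi\in\supp g_k$, there is $\xi'\in Y_k$ such that $\xi$ is $\nu/2$-screened from
$Y(\nu e^k/4)$ at all scales $e^j$ with $j\in J(\xi')$, $j>k$. So
Lemma \ref{l:onescale}, rescaled by $e^k$, gives for every $f$ with spectrum in $Y(\nu e^k/4)$
\begin{equation}\label{e:step}
\|\chi_kf\|^2\leq\|f\|^2-\tfrac34\|\one_{O_k}f\|^2
\leq\|f\|^2-c\langle(g_k(D)-\eps)f,f\rangle\leq\|w_k(D)f\|^2 .
\end{equation}

3. Let $Q$ be a large integer, chosen after $K$. Split $Y$ into $Q$ parts, one for
each residue class modulo $Q$, so that each point lies in $Y_k$ for at least
$(\theta N/2-L)/Q$ values of $k$ in its class. It suffices to treat $f$ with $\hat f$
vanishing outside one part. Let $k_1<\dots<k_m$ list the elements of that class in $[0,N]$, and put
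\[
f_0=f,\qquad f_j=\chi_{k_j}f_{j-1},\qquad W_j=\prod_{i>j}w_{k_i}.
\]
If $2Ke^{-Q}\leq\nu/4$, then $f_{j-1}$ has spectrum in $Y(\nu e^{k_j}/4)$. We claim that
\begin{equation}\label{e:commutator}
\|W_j(D)\chi_{k_j}W_j(D)^{-1}-\chi_{k_j}\|\leq C_Ke^{-Q}.
\end{equation}
Indeed, $\log W_j$ has Lipschitz constant $\cO(e^{-k_j-Q})$, and multiplication by
$\chi_{k_j}$ moves frequencies by at most $Ke^{k_j}$. On functions with spectrum
in a cube of side $e^{k_j}$, we may thus replace $W_j$ by a constant, with relative error
$\cO_K(e^{-Q})$. The images of different cubes have spectra with overlap
$\cO_K(1)$, and \eqref{e:commutator} follows.

Apply \eqref{e:step} to $W_j(D)f_{j-1}$ and use \eqref{e:commutator}. Since $w_k\geq1/2$,
\[
\|W_j(D)f_j\|\leq(1+2C_Ke^{-Q})\|W_{j-1}(D)f_{j-1}\|.
\]
On the chosen part of $Y$ we have $W_0\leq Ce^{-c\theta m/8}$. Therefore
\[
\big(\min_k\inf_X\chi_k\big)^m\|\one_Xf\|\leq\|f_m\|
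\leq C(1+2C_Ke^{-Q})^me^{-c\theta m/8}\|f\|.
\]
The constant $c$ does not depend on $K$ or $Q$. Taking first $K$ and then $Q$
large gives $\|\one_Xf\|\leq Ce^{-c\theta m/16}\|f\|$, and $m\geq N/Q-1$.
\end{proof}

\subsection{Sets close to spheres}
Let $n\geq2$. Let $\mathfrak S$ be a family of $(n-1)$-spheres in $\R^n$ such that
\begin{equation}\label{e:spheres}
\text{each ball of radius $r$ meets at most $C_0$ of them with radius in }(r/e,r].
\end{equation}
An interval of integers $(j,k]\subset(0,N]$ is \emph{spherical for $\xi$} if $\xi$
lies within $C_0e^j$ of a member of $\mathfrak S$ with radius in $(e^{k-1},e^k]$.

\begin{prop}\label{p:sphere}
Given $\nu_0,C_0,\theta>0$, there are $L_0,C,\beta>0$ with the following property.
If \eqref{e:porous} holds and, for each $\xi\in Y$, the spherical intervals of
length at least $L_0$ cover $\theta N$ or more integers, then
$\|\one_X\one_Y(D)\|\leq Ce^{-\beta N}$.
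\end{prop}

We use the estimate of Du--Zhang \cite[Corollary 1.7, Theorem 2.3]{DuZ}.
If $n/2<\alpha<n$, $0\leq H\leq1$, and $\int_{B(x,r)}H\leq r^\alpha$ for all $x$
and all $r\geq1$, then for $R\geq1$ and $\eps>0$,
\begin{equation}\label{e:DuZ}
\int_{B(0,R)}|\widehat{F\,d\sigma}|^2H\,dx\leq C_\eps R^{\alpha/n+\eps}\|F\|_{L^2(\mathbb S^{n-1})}^2 .
\end{equation}
It is stated there for the paraboloid. The spherical form is the one that
yields \cite[Theorem 2.8]{DuZ}; see \cite[Remark 2.5]{DG}.

\begin{proof}
1. Let $\chi_k=C\one_{X(e^{-k})}*\phi_{e^k}$, with $C$ such that $\chi_k\geq1$ on $X$.
We claim that there are $C_1,c>0$ such that
\begin{equation}\label{e:visit}
\|\chi_kf\|\leq C_1e^{-c(k-j)}\|f\|,\qquad0\leq j<k\leq N,
\end{equation}
whenever the spectrum of $f$ lies within $(C_0+2)e^j$ of the members of
$\mathfrak S$ with radius in $(e^{k-1},e^k]$. We may assume that $R=e^{k-j}$ is large.

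Split $\hat f$ over cubes of side $e^k$. The spectra of the products with $\chi_k$
have bounded overlap, so by \eqref{e:spheres} it suffices to treat a single sphere.
Modulate and dilate to make it the unit sphere. Then $f$ has spectrum in
$\{||\xi|-1|\leq C/R\}$, and $X$ is porous at scales from $e$ to $R/e$.
Subdivide cubes repeatedly into a fixed large number of subcubes. At each step
porosity lets us discard one of them. This gives
$\int_{B(x,r)}\chi_k^2\leq Cr^\alpha$ for $1\leq r\leq R$, with
$\alpha=\alpha(\nu_0)\in(n/2,n)$.

Write $f$ in polar frequency coordinates, apply \eqref{e:DuZ} on each sphere, and use
Cauchy--Schwarz in the radius. On every ball $B$ of radius $R$ we get
\[
\|\one_B\chi_kf\|^2\leq CR^{\alpha/n-1+\eps}\|f\|^2 .
\]
Now cover $\R^n$ by such balls $B(x_i,R)$ with bounded overlap. Apply the last
bound to $\psi((\cdot-x_i)/R)f$, where $\psi$ is Schwartz, has compact spectrum,
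and $|\psi|\geq1$ on the unit ball. Summing over $i$ proves \eqref{e:visit}.

2. By the Vitali lemma, each $\xi\in Y$ has disjoint spherical intervals
$(j_1,k_1],\dots,(j_m,k_m]$, listed in increasing order, each of length at least
$L_0$ and of total length at least $\theta N/3$. Since $m\leq N/L_0$, there are at most
$Ce^{\eps(L_0)N}$ possible lists, where $\eps(L_0)\to0$ as $L_0\to\infty$.
Split $Y$ according to the list, and let $\hat f$ vanish outside one part.
Multiplication by $\chi_{k_{i-1}}\cdots\chi_{k_1}$ moves frequencies by at most
$2e^{j_i}$. So \eqref{e:visit} can be applied $m$ times, which gives
\[
\|\one_Xf\|\leq\|\chi_{k_m}\cdots\chi_{k_1}f\|\leq C_1^{N/L_0}e^{-c\theta N/3}\|f\|.
\]
Sum over the lists and take $L_0$ large.
\end{proof}

\section{Decay of the propagator}\label{s:key}

This section proves Theorem \ref{t:key}. Throughout, $h$ is small.

\subsection{Partition of unity}
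Choose smooth $g_1,g_2\geq0$ on $S^*M$ with $g_1+g_2=1$ and
$\supp g_1\subset\mathcal U$, each vanishing on a nonempty open set.
Take $\eps_0\in(0,1/2]$ and nonempty open sets $W_i$ at distance more than
$2\eps_0$ from $\supp g_i$. Apply Lemma \ref{l:geometry} to $\pm W_1,\pm W_2$,
where $-W$ is the set of reversed covectors. This fixes $R_0$ and $\mathcal P$.

A geodesic \emph{follows} $\Sigma$ on an interval if $D_\Sigma\leq2$ there.
Let $\mathcal T\subset S^*M$ be the set of covectors whose lifted geodesic satisfies:
\begin{enumerate}
\item[(i)] it follows some $\Sigma\in\mathcal P$ on $[0,\tau]$;
\item[(ii)] every $\Sigma\in\mathcal P$ that it follows on $[0,\tau]$ is followed
on $[-2\tau,\tau]$.
\end{enumerate}
Take $0\leq g_{\mathcal T}\leq1$ equal to $1$ near $\mathcal T$ and supported in
$\mathcal T(e^{-3\tau})$, with derivatives of order $k$ bounded by $C_ke^{3k\tau}$.
For a word $\mathbf w\in\{1,2\}^\tau$ put
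$g_{\mathbf w}=\prod_{j=0}^{\tau-1}g_{w_j}\circ\varphi_j$. Then $b$ is the sum over $\mathbf w$
of the \emph{persistent pieces} $bg_{\mathbf w}g_{\mathcal T}$ and the
\emph{transient pieces} $bg_{\mathbf w}(1-g_{\mathcal T})$. These are uniformly
bounded in $S_0$.

\begin{prop}\label{p:words}
There is $\beta_1>0$, independent of $\alpha$, with the following property.
Let $b_j$, $-55\leq j\leq54$, be pieces of $b$. If $b_{50}$ is transient, or if all the
$b_j$ are persistent, then
\[
\|\Op(b_{54})(54\tau)\cdots\Op(b_0)(0)\cdots\Op(b_{-55})(-55\tau)\|\leq Ch^{\beta_1}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:key} from Proposition \ref{p:words}]
Up to a unitary factor the operator is $\Op(b)(219\tau)\cdots\Op(b)(0)$.
Expand each factor into pieces. A nonzero piece has at most $\alpha\tau$ letters
equal to $1$. So there are at most $Ch^{-\eps(\alpha)}$ terms, where
$\eps(\alpha)\to0$ as $\alpha\to0$. Consider one term. If the factor with some index
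$j\in[105,214]$ is transient, apply the proposition to the factors
$j-105,\dots,j+4$. Otherwise apply it to the factors $105,\dots,214$.
The remaining factors are bounded. Now choose $\alpha$ with $\eps(\alpha)<\beta_1$.
\end{proof}

\subsection{Reduction to the boundary}
By \eqref{e:egorov}, the product in Proposition \ref{p:words} equals
$\Op^s(b_+)\Op^u(b_-)+\cO(h^{1/3})$, where
\[
b_+=\prod_{j=0}^{54}b_j\circ\varphi_{j\tau},\qquad
b_-=\prod_{j=-55}^{-1}b_j\circ\varphi_{j\tau}.
\]
By \eqref{e:move} and a fixed finite partition $\sum q_k^2=1$, we may assume that
$b_\pm$ are supported in a small conic neighborhood $V$ of one covector.
Lift $V$ to an upper half-space model in which this covector is based at $(0,1/2)$ and
points along $e_1$. Its geodesic is $\frac12(e_1\tanh t,1/\cosh t)$.
Let $x_\pm(\rho)\in\R^n$ be the forward and backward endpoints of $\rho\in V$. They
are close to $\pm e_1/2$. Put
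\[
\Omega_\pm=\big(x_\pm(\supp b_\pm)\big)(h^{3/5}).
\]
If $V$ is small enough and $|x-x_\pm(\rho)|\leq h^{3/5}$, then
\begin{equation}\label{e:shadow}
d\big(\varphi_{\pm t}(\rho),\pm\rho(x,t)\big)\leq2\eps_0\leq1,\qquad25\tau\leq t\leq56\tau .
\end{equation}
Concatenate the words of the $b_j$ to get letters $w_t$, $-55\tau\leq t<55\tau$. Then
\begin{equation}\label{e:avoid}
\rho(x,t)\notin\pm W_{w_{\pm t}}\quad\text{for }x\in\Omega_\pm,\ t\in[25\tau,55\tau)\cap\mathbb Z.
\end{equation}

\begin{lem}\label{l:reduce}
For any $b_+\in S_s$ and $b_-\in S_u$ supported in $V$,
\[
\|\Op^s(b_+)\Op^u(b_-)\|\leq C\sup_{p,I,J}\|\one_{\Omega_+\cap I}\,\mathcal F\,\one_{\Omega_-\cap J}\|+\cO(h^\infty).
\]
Here $p\in[1/2,2]$, and $I,J$ are balls of radius $h^{1/3}$ meeting
$\Omega_+,\Omega_-$. The operator $\mathcal F$ has kernel
\[
h^{-n/2}e^{ip\langle x-x_0,B(y-y_0)\rangle/h},\qquad B=-2|x_0-y_0|^{-2}B_0,
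\]
where $B_0$ is the reflection in $(x_0-y_0)^\perp$. For each $I,J$, the points
$x_0,y_0$ may be chosen freely in the doubled balls $2I,2J$.
\end{lem}

\begin{proof}
1. The first step is the argument of \cite[\S5]{DJ}; the results that it takes from
\cite{DZ} hold in every dimension. By \cite[Lemma 4.7]{DZ} there are exact
symplectomorphisms from $V$ into $T^*(\R^+\times\mathbb S^n)$ which send $L_s$,
respectively $L_u$, to the vertical foliation. Their base components are
$(|\xi|,x_+)$ and $(|\xi|,x_-)$. Conjugate by Fourier integral operators
quantizing them. Modulo $\cO(h^\infty)$, this turns $\Op^s(b_+)$ and $\Op^u(b_-)$
into operators of the model calculus, with symbols supported in the images of $\supp b_\pm$.

By \cite[Lemma 4.9]{DZ}, the transition between the two models is, modulo
$\cO(h^\infty)$, a compactly microlocalized pseudodifferential operator composed with
an operator that acts for each fixed $p=|\xi|$ by the kernel
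\[
\mathcal B_p(x,y)=h^{-n/2}e^{ip\Phi(x,y)/h}\chi(x,y),\qquad\Phi=\log|x-y|^2 .
\]
Here $\chi$ is smooth and supported off the diagonal. Passing from
$\mathbb S^n$ to $\R^n$ only introduces smooth Jacobians and unimodular factors
depending on $x$ alone or on $y$ alone.

Take cutoffs $\chi_\pm$ supported in $\Omega_\pm$, equal to $1$ on the
$h^{3/5}/2$-neighborhoods of $x_\pm(\supp b_\pm)$, with derivatives of order $k$
bounded by $C_kh^{-3k/5}$. The model calculus lets us insert them at a cost $\cO(h^\infty)$.
It remains to bound $\chi_+\mathcal B_p\chi_-$ for $p\in[1/2,2]$.

2. Take partitions of unity $\psi_I,\psi_J$ adapted to boundedly overlapping balls
of radius $h^{1/3}$, and put $A_{IJ}=\chi_+\psi_I\mathcal B_p\psi_J\chi_-$.
Then $A_{IJ}^*A_{I'J'}=0$ unless $I$ meets $I'$. If $d(J,J')\geq h^{1/3}$, this product is
$\cO(h^\infty)$. Indeed, $|\partial_x\Phi(x,y)-\partial_x\Phi(x,y')|\geq c|y-y'|$, so
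each integration by parts in $x$ gains $h^{1-1/3-3/5}=h^{1/15}$. The products
$A_{IJ}A_{I'J'}^*$ behave symmetrically. By the Cotlar--Stein lemma it suffices to
bound each $A_{IJ}$.

3. We have $\partial_x\partial_y\Phi(x_0,y_0)=B$. So on $2I\times2J$,
\[
\Phi(x,y)=\Phi(x,y_0)+\Phi(x_0,y)-\Phi(x_0,y_0)+\langle x-x_0,B(y-y_0)\rangle+h\,r(x,y),
\]
where $r$ is bounded in $C^\infty$ as a function of $h^{-1/3}(x-x_0,y-y_0)$.
Expand $e^{ipr}\chi\psi_I\psi_J$ in a Fourier series in these variables. Its
coefficients are absolutely summable, uniformly in $h$. Each term is a product of a function of
$x$ and a function of $y$, and the lemma follows.
\end{proof}

\subsection{The transient case}
Suppose $b_{50}$ is transient. Put $N=5\tau$, $\theta=1/25$, and
\[
Y=e^{52\tau}(\Omega_+\cap I),\qquad X=ph^{-1}e^{-52\tau}B\big((\Omega_-\cap J)-y_0\big).
\]
The norm in Lemma \ref{l:reduce} is at most $C\|\one_X\one_Y(D)\|$.
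The similarity defining $X$ has ratio comparable to $e^{48\tau}$. By
\eqref{e:avoid} and Lemma \ref{l:geometry}(a), $\Omega_-$ is porous at all scales in
$[e^{-54\tau},e^{-26\tau}]$. So $X$ satisfies \eqref{e:porous} with a fixed $\nu_0$.

For each $\Sigma\in\mathcal P$ with $t_\Sigma>-\infty$, take the $(n-1)$-sphere with the
same center and radius as $\partial\Sigma$; it contains $\partial\Sigma$.
Let $\mathfrak S$ consist of these spheres, dilated by $e^{52\tau}$.
Before dilation, if $B(x,r)$ meets such a sphere with radius in $(r/e,r]$, then the
highest point of $\Sigma$ is at bounded hyperbolic distance from $(x,r)$. Since $M$ is
compact and $\mathcal P$ is locally finite, \eqref{e:spheres} holds.

Take $C_0$ larger also than the constants $C_3,C_{R_0}$ in \eqref{e:near2}.
Let $L_0$ be given by Proposition \ref{p:sphere}. Then apply
Lemma \ref{l:geometry}(b) with $L=L_0+R_0$ to get $m$ and $\nu$.
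(If $n=1$, then $\mathcal P$ is empty, and $L=1$ will do.)

Let $\xi=e^{52\tau}x\in Y$. Choose $\rho\in\supp b_+$ with
$|x-x_+(\rho)|\leq h^{3/5}$. Then $\varphi_{50\tau}(\rho)\notin\mathcal T$, and there are two cases.

\emph{Condition (ii) fails.} The geodesic of $\rho$ follows some $\Sigma$ on
$[50\tau,51\tau]$ but not on $[48\tau,51\tau]$. By \eqref{e:shadow} and \eqref{e:near2},
\[
d(x,\partial\Sigma)\leq C_0e^{-51\tau},\qquad t_\Sigma\leq50\tau+3 .
\]
If $t_\Sigma\leq47\tau$, then \eqref{e:near1} and \eqref{e:shadow} show that $\Sigma$ is
also followed on $[48\tau,50\tau]$, a contradiction. So $t_\Sigma>47\tau$, and
$(\tau,\lceil52\tau-t_\Sigma\rceil]$ is a spherical interval for $\xi$.
Its length is at least $\tau-3\geq\max(L_0,\theta N)$.

\emph{Condition (i) fails.} For each integer $t\in[51.5\tau,52\tau)$, apply
Lemma \ref{l:geometry}(b) to $(x,t)$ with $W=W_{w_t}$. If (b1) holds, then by
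\eqref{e:avoid} the point $\xi$ is $\nu$-screened from $Y$ at scale
$e^{52\tau-t+m}$. If (b2) holds, then \eqref{e:near2} gives $\Sigma$ with
\[
d(x,\partial\Sigma)\leq C_0e^{-t},\qquad t_\Sigma\leq t-L_0 .
\]
Again $t_\Sigma>47\tau$, since otherwise $\Sigma$ would be followed on
$[50\tau,51\tau]$. Hence $(52\tau-t,\lceil52\tau-t_\Sigma\rceil]$ is a spherical
interval of length at least $L_0$, and it contains $52\tau-t+1$.
One of (b1), (b2) occurs for at least $\tau/5=\theta N$ values of $t$.

Thus $Y$ is the union of a set satisfying the hypothesis of
Proposition \ref{p:screen} and a set satisfying that of Proposition \ref{p:sphere}.
We conclude that $\|\one_X\one_Y(D)\|\leq Ce^{-\beta N}$, which is a positive power of $h$.

\subsection{The persistent case}
Suppose all the $b_j$ are persistent. If $\varphi_{j\tau}(\rho)\in\mathcal T(e^{-3\tau})$,
then on $[(j-2)\tau,(j+1)\tau]$ the geodesic of $\rho$ stays within distance $1$ of a
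time translate of a geodesic from $\mathcal T$. By (ii) and \eqref{e:convex}, for each
$\Sigma\in\mathcal P$,
\begin{equation}\label{e:chain}
D_\Sigma\leq1\text{ on }[j\tau,(j+1)\tau]\ \Longrightarrow\
\begin{cases}
D_\Sigma\leq3\text{ on }[(j-2)\tau,(j+1)\tau],\\
D_\Sigma\leq1\text{ on }[(j-1)\tau,j\tau].
\end{cases}
\end{equation}
By (i), the right side holds for at least one $\Sigma$. Start at $j=54$ and descend
to $j=0$. It follows that each $\rho\in\supp b_+$ has a plane with $D_\Sigma\leq3$
on $[-2\tau,55\tau]$. This plane belongs to a finite subset of $\mathcal P$ that depends only on $V$.

Take a smooth $\psi$ with values in $[0,1]$, equal to $1$ on $[0,3]$ and
vanishing on $[4,\infty)$. Define functions on $V$ by
\[
\chi_\Sigma=\psi(D_\Sigma(54\tau)),\qquad
q_\Sigma=\psi(D_\Sigma(-2\tau))\,\psi(D_\Sigma(2\tau)).
\]
They satisfy the derivative bounds of $S_s$ and $S_0$ respectively.
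Order the finite set of planes. Since $\prod_\Sigma(1-\chi_\Sigma q_\Sigma)=0$ on $\supp b_+$,
\[
b_+=\sum_\Sigma b_\Sigma\chi_\Sigma q_\Sigma,\qquad
b_\Sigma=b_+\prod_{\Sigma'<\Sigma}(1-\chi_{\Sigma'}q_{\Sigma'}).
\]
By \eqref{e:move}, it suffices to bound $\Op^s(b_\Sigma\chi_\Sigma)\Op^u(q_\Sigma b_-)$.

On the support of the first symbol, $D_\Sigma(54\tau)\leq4$. On the support of the
second, $D_\Sigma\leq1$ on $[-\tau,0]$ by \eqref{e:convex}. Then \eqref{e:chain}
for $j=-1,\dots,-55$ gives $D_\Sigma(-54\tau)\leq3$. By \eqref{e:shadow} and
\eqref{e:near2}, the sets $\Omega_\pm$ attached to these two symbols both lie within
$Ch^{0.54}$ of $\partial\Sigma$.

Choose a hypersphere or hyperplane $Z\supset\partial\Sigma$, independent of $h$. Apply
Lemma \ref{l:reduce} with $x_0,y_0\in Z$. As $h^{2/3}\leq h^{0.54}$, the sets
$\Omega_+\cap I$ and $\Omega_-\cap J$ lie within $Ch^{0.54}$ of the tangent hyperplanes of $Z$
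at $x_0$ and $y_0$. Reflection in the perpendicular bisector of $x_0$ and $y_0$
preserves $Z$, so $B_0$ maps $T_{y_0}Z$ onto $T_{x_0}Z$.

In suitable orthonormal coordinates, $\mathcal F$ is therefore a semiclassical Fourier
transform, and both sets lie in the slab where the last coordinate is $\cO(h^{0.54})$. Use
Plancherel's theorem in the first $n-1$ variables and the Hilbert--Schmidt bound in
the last. The norm is at most $Ch^{0.54-1/2}=Ch^{0.04}$. This completes the proof of
Proposition \ref{p:words}, and so of Theorem \ref{t:key}.

\section{Proof of the theorems}\label{s:proofs}

In this section $\psi\in C_c^\infty((-1,1))$ equals $1$ on $[0,1/2]$. The function
$\chi\in C_c^\infty((1/2,2))$ equals $1$ near $1$, and we also write $\chi$ for the symbol $\chi(|\xi|)$.

\subsection{Resolvent estimate}
We prove Theorem \ref{t:gap}. By complex conjugation we may take
$\lambda=h^{-1}+i\eta$ with $|\eta|\leq1$. Let $\kappa\in(0,1]$ be a H\"older
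exponent of $a$. Mollify $a$ to get $a_h\geq0$ with
\[
\|a-a_h\|_{L^\infty}=\cO(h^{\kappa/100}),\qquad\partial^\alpha a_h=\cO(h^{-|\alpha|/100}).
\]
Suppose $P(\lambda)u=f$, and put $\mathcal R=h^{\kappa/100}\|u\|+h\|f\|$. The equation gives
\[
\|\nabla u\|\leq Ch^{-1}\|u\|+Ch\|f\|,\qquad
\|(\Lambda^2-\lambda^2)(a_hu)\|\leq Ch^{-1.01}\|u\|+C\|f\|.
\]
We have $\|(\Lambda+\lambda)^{-1}\|\leq h$ and
$2\lambda(\Lambda+\lambda)^{-1}=1-(\Lambda+\lambda)^{-2}(\Lambda^2-\lambda^2)$. Hence
\begin{multline*}
(\Lambda-ia_h-\lambda)u=(\Lambda+\lambda)^{-1}\big(f+2i\lambda(a-a_h)u\big)\\
-i(\Lambda+\lambda)^{-2}(\Lambda^2-\lambda^2)(a_hu)=\cO(\mathcal R).
\end{multline*}
In particular $\|(\Lambda-\lambda)u\|\leq C\|u\|+Ch\|f\|$, so $u=\Op(\chi)u+\cO(\mathcal R)$.
The damped propagator $U_a(t)=e^{-it(\Lambda-ia_h)}$ is a contraction for $t\geq0$.
Duhamel's formula gives
\begin{equation}\label{e:duhamel}
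u=e^{i\tau\lambda}U_a(\tau)\Op(\chi)u+\cO(\tau e^{|\eta|\tau}\mathcal R).
\end{equation}

Let $\Theta_t=\int_0^ta_h\circ\varphi_s\,ds$ and $v_t=\chi e^{-\Theta_t}$. For $0\leq t\leq\tau$,
both $v_t$ and $(a_h\circ\varphi_t)v_t$ are bounded in $S_0$. By \eqref{e:egorov}, with a
spectral cutoff inserted next to $a_h$,
\begin{multline*}
\partial_t\big[U_a(\tau-t)U(t)\Op(v_t)\big]\\
=U_a(\tau-t)U(t)\big[a_h(t)\Op(v_t)-\Op((a_h\circ\varphi_t)v_t)\big]=\cO(h^{1/3}).
\end{multline*}
Thus $U_a(\tau)\Op(\chi)=U(\tau)\Op(v_\tau)+\cO(\tau h^{1/3})$.

Choose $c_0>0$ so that $\mathcal U=\{\int_0^1a\circ\varphi_s\,ds>2c_0\}$ is nonempty,
and take $\alpha$ from Theorem \ref{t:key}. For small $h$ we have $\Theta_1>c_0$ on
$\mathcal U$. So $b=v_\tau\psi(\Theta_\tau/(c_0\alpha\tau))$ satisfies the hypothesis of that theorem.
Moreover $e^{c_0\alpha\tau/2}(v_\tau-b)$ is bounded in $S_0$. Hence for some $\beta'>0$,
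\eqref{e:duhamel} becomes
\[
u=e^{i\tau\lambda}U(\tau)\Op(b)u+\cO\big(\tau e^{|\eta|\tau}(h^{\beta'}\|u\|+h\|f\|)\big).
\]
Iterate this $220$ times and apply Theorem \ref{t:key}. With $\beta''=\min(\beta,\beta')$,
\[
\|u\|\leq C\tau h^{-3|\eta|}(h^{\beta''}\|u\|+h\|f\|).
\]
For $|\eta|\leq\beta''/4$ and small $h$, the first term on the right is absorbed.
Since $P(\lambda)$ is Fredholm of index zero, Theorem \ref{t:gap} follows.

\subsection{From the resolvent to the energy}
Let $\mathcal E=(H^1/\mathbb C)\times L^2$, with the energy norm. Equation \eqref{e:wave}
defines a contraction semigroup on $\mathcal E$. Its generator
$\mathcal A(v,w)=(w,\Delta v-2aw)$ has domain $(H^2/\mathbb C)\times H^1$ and compact resolvent.
For $\lambda\neq0$, the number $-i\lambda$ is an eigenvalue of $\mathcal A$ exactly when
$P(\lambda)$ is not injective. For real $\lambda\neq0$, a null vector $u$ of $P(\lambda)$
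satisfies $\int a|u|^2=0$, so it vanishes by unique continuation. Since $\int a>0$,
zero is not an eigenvalue either.

Solving $(\mu-\mathcal A)(v,w)=(f_0,f_1)$ amounts to solving
$P(i\mu)v=f_1+(\mu+2a)f_0$. So by Theorem \ref{t:gap} there are $\gamma_1\in(0,1)$ and
$k\in\mathbb N$ such that $\|(\mu-\mathcal A)^{-1}\|\leq C\langle\mu\rangle^{k-2}$ for
$|\Re\mu|\leq\gamma_1$. Shift the contour in the inverse Laplace transform. For $0<\eps\leq1$,
\[
e^{t\mathcal A}(1-\eps\mathcal A)^{-k}
=\frac1{2\pi i}\int_{\Re\mu=-\gamma_1}\frac{e^{t\mu}(\mu-\mathcal A)^{-1}}{(1-\eps\mu)^k}\,d\mu
=\cO(\eps^{-k}e^{-\gamma_1t}).
\]
Also $\|(1-(1-\eps\mathcal A)^{-k})\mathbf v\|_{\mathcal E}\leq k\eps\|\mathcal A\mathbf v\|_{\mathcal E}$.
Taking $\eps=e^{-\gamma_1t/(k+1)}$ proves \eqref{e:decay} for $s=1$.
Interpolation with the contraction bound at $s=0$ proves Theorem \ref{t:decay}.

\subsection{Control of eigenfunctions}
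We prove Theorem \ref{t:control}. Choose $g\in C^\infty(S^*M;[0,1])$ equal to $1$ on a
nonempty open set $\mathcal U$, and shrink the support of $\chi$, so that $q\neq0$ on
$\supp(\chi g)$. Put
\[
\mathcal R=\|\Op(q)u\|+\tau\|(\Lambda-h^{-1})u\|+h^{1/3}\|u\|.
\]
Then $u=\Op(\chi)u+\cO(\mathcal R)$, and $U(t)u=e^{-it/h}u+\cO(\mathcal R)$ for
$0\leq t\leq\tau$. By ellipticity, $\Op(\chi g)u=\cO(\mathcal R)$.
Let $\bar g=\tau^{-1}\sum_{j=0}^{\tau-1}g\circ\varphi_j$. By \eqref{e:egorov},
$\Op(\chi\bar g)u=\cO(\mathcal R)$.

Theorem \ref{t:key} applies to $b=\chi\psi(\bar g/\alpha)$. The symbol $\chi-b$ is the
product of $\chi\bar g$ and an element of $S_0$, so $\Op(\chi-b)u=\cO(\mathcal R)$. Hence
$u=e^{i\tau/h}U(\tau)\Op(b)u+\cO(\mathcal R)$. Iteration gives
$\|u\|\leq Ch^\beta\|u\|+C\mathcal R$. To conclude, note that
$\|(\Lambda-h^{-1})u\|\leq h^{-1}\|(-h^2\Delta-1)u\|$.

\subsection{Continuous damping}
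We prove Theorem \ref{t:continuous}. Write $\mathcal A_a,P_a$ to show the damping,
which may now be complex and merely bounded. Let $\mathcal C_m$ be the set of $a\in\mathcal C$ with
\begin{equation}\label{e:Cm}
\|e^{t\mathcal A_a}\mathbf v\|_{\mathcal E}\leq me^{-t/m}\|\mathbf v\|_{\mathcal H^m}
\quad\text{for all }t\geq0,\ \mathbf v\in\mathcal H^m .
\end{equation}
By Duhamel's formula, \eqref{e:Cm} passes to bounded almost everywhere limits of dampings. In particular
$\mathcal C_m$ is closed. It suffices to show that it has empty interior in the
complete space $\mathcal C$. If not, it has an interior point $a\not\equiv0$ which is
smooth and vanishes near $\sigma$. Fix a small ball $\omega$, centered at $x$, on which $\inf a>0$.

1. \emph{There are $\eps,\gamma>0$ such that $P_{a+r}(\lambda)$ is injective whenever
$\Im\lambda>-\gamma$, $\lambda\neq0$, and $r$ is a complex function with $|r|\leq\eps\one_\omega$.}

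Put $a_z=a+\Re r+2z\Im r$ for $|z|\leq1$, so that $a_{i/2}=a+r$. If $\eps$ is small and $z$ is
real, then $a_z$ is a bounded almost everywhere limit of elements of $\mathcal C_m$. So it
satisfies \eqref{e:Cm}. For all $z$, the energy identity gives
$\|e^{t\mathcal A_{a_z}}\|\leq e^{6\eps t}$. The semigroup is holomorphic in $z$.
The two constants theorem on the upper half-disc gives, with an absolute $\vartheta>0$,
\[
\|e^{t\mathcal A_{a+r}}\mathbf v\|_{\mathcal E}\leq Ce^{(6\eps-\vartheta/m)t}\|\mathbf v\|_{\mathcal H^m}.
\]
Take $\gamma=\vartheta/(2m)$ and $6\eps\leq\gamma$. If $-i\lambda$ is an eigenvalue of
$\mathcal A_{a+r}$, pair this bound with an eigenvector of the adjoint. As smooth data are
dense in $\mathcal E$, we get $\Im\lambda\leq-\gamma$.

2. \emph{For these $\lambda$, the operator $A=2i\lambda\one_\omega P_a(\lambda)^{-1}\one_\omega$
has norm less than $1/\eps$.}

The operator $A$ is compact and equals its transpose. By the Takagi factorization
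there is $f\in L^2(\omega)$, $f\neq0$, with $Af=\|A\|\bar f$. Suppose $\|A\|\geq1/\eps$.
Put $r=f/(\|A\|\bar f)$ where $f\neq0$, and $r=0$ elsewhere. Then
$u=2i\lambda P_a(\lambda)^{-1}f$ satisfies $ru=f$, so $P_{a+r}(\lambda)u=0$. This contradicts step 1.

3. Let $F\in L^2([0,1]\times\omega)$, and let $v$ solve
$(\partial_t^2-\Delta+2a\partial_t)v=F$ with $v=0$ for $t<0$. The singularity of $A$ at
$\lambda=0$ is removable, so step 2 and the Paley--Wiener theorem give
\begin{equation}\label{e:noloss}
\|e^{\gamma t}\partial_tv\|_{L^2(\R\times\omega)}\leq C\|F\|_{L^2}.
\end{equation}
Let $g\in\Gamma$ translate along a lift of $\sigma$, and let $\tilde x$ be a lift of $x$.
The segment from $\tilde x$ to $g^k\tilde x$ projects to a geodesic loop at $x$, of length
$t_k\to\infty$. By \eqref{e:convex}, the integral of $a$ along this loop is bounded
independently of $k$.

Fix $k$. The Gaussian beam construction \cite{Ral,Le} gives solutions $v_j$ of
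\eqref{e:wave}, of initial energy one, with $v_j\to0$ in $L^2([0,t_k]\times M)$. Their kinetic
energy concentrates at the point moving along the loop, with limiting mass
$\frac12\exp(-2\int_0^ta)$. Multiply $v_j$ by a fixed function of $t$ which rises from $0$ to $1$
during a short initial interval in which the loop stays in $\omega$. The resulting source is
bounded in $L^2$, and its part outside $\omega$ tends to zero as $j\to\infty$.
So \eqref{e:noloss} gives $ce^{\gamma(t_k-1)}\leq C$, with $c,C>0$ independent of $k$.
This is impossible for large $k$, and Theorem \ref{t:continuous} is proved.

\subsection{Final remarks}
The natural conjecture is that Theorems \ref{t:decay} and \ref{t:control} hold on every
compact negatively curved manifold. We do not prove this. Constant curvature enters through
Lemma \ref{l:geometry} and through the equality of all expansion rates, which lets a single
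pair of times see every transverse direction. Variable curvature in dimension at least three,
including the complex hyperbolic case, is left open. Our constants are also ineffective, because
of \eqref{e:DM} and the compactness argument in Lemma \ref{l:onescale}.

\end{document}
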